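\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Theorem}[definition]{Theorem}
\newtheorem{Proposition}[definition]{Proposition}
\newtheorem{Lemma}[definition]{Lemma}
\newtheorem{Corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ul}{\underline}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
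\newcommand{\cZ}{\mathcal Z}

\title{Inextendibility of strong curvature singularities\\ for $W^{1,p}$-Lorentzian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in a globally hyperbolic spacetime satisfying the null energy condition, the tidal forces along incomplete geodesics limit the regularity of every extension. If almost all incomplete null geodesics end in a strong singularity in the sense of Tipler, there is no continuous extension with locally integrable Christoffel symbols. If the spacetime is vacuum and they are strong in the weaker sense of Kr\'olak, there is no continuous extension with locally square integrable Christoffel symbols. The latter is the inextendibility required in Christodoulou's formulation of strong cosmic censorship. Both statements, and their timelike analogues, follow from one curvature estimate whose exponents are sharp. No symmetry, gauge or upper curvature bound is assumed. The proof rests on an averaged Riccati comparison whose error is controlled by first derivatives of the metric.
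\end{abstract}

\section{Introduction}\label{sec:intro}

The singularity theorems of General Relativity produce an incomplete causal geodesic, but they do not say whether anything singular happens at its end. One way to strengthen them is to admit rougher metrics. Graf, Grant, Kunzinger and Steinbauer~\cite{GGKS} proved the Hawking--Penrose theorem for $C^{1,1}$-metrics. It has since been carried over to $C^1$-metrics under a non-branching assumption~\cite{KOSS}, and Hawking's theorem to Lipschitz~\cite{CGHKS} and certain H\"older metrics~\cite{KRSV}. Such results exclude \emph{complete} extensions that retain the hypotheses. They leave open the question behind them: when is it impossible to continue a spacetime at all?

For $C^2$-extensions there is a classical test. Some geodesic must cross the boundary, and along it the curvature is bounded in a parallel frame. Curvature blow-up along all incomplete geodesics therefore implies $C^2$-inextendibility. The Einstein equations, however, make sense for continuous metrics with locally square integrable Christoffel symbols, and Christodoulou's formulation of strong cosmic censorship~\cite{Chr,DL} asks for inextendibility in this class. Here the test breaks down. The curvature of the extension is a distribution and cannot be restricted to a curve. Nor does it suffice to exhibit blow-up of the Christoffel symbols in one chart, since another extension may attach the boundary with a different differentiable structure.

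Two notions of the strength of a singularity were proposed long ago with such questions in mind. We use them in the form given by Clarke and Kr\'olak~\cite{CK}.

\begin{definition}\label{def:strong}
Let $\gamma\colon[0,T)\to M$ be a future inextendible causal geodesic with $T<\infty$. For $a\in[0,T)$ let $V_a(s)$ be the volume spanned at $\gamma(s)$ by a basis of the normal Jacobi fields that vanish at $a$.\footnote{In the null case, Jacobi fields are taken modulo $\dot\gamma$.} We call $\gamma$
\begin{enumerate}[label=(\roman*),noitemsep]
\item \emph{Tipler strong}~\cite{Tipler} if $\liminf_{s\to T}V_a(s)=0$ for every $a$;
\item \emph{Kr\'olak strong}~\cite{Krolak} if, for every $a$, $\dot V_a$ is negative somewhere in $(a,T)$.
\end{enumerate}
\end{definition}

The first condition is typical of big bang singularities. The second also includes the much milder singularities expected inside rotating black holes. Tipler conjectured that a strong singularity admits no continuous extension (see~\cite{MSS} for an account), but an example of Ori~\cite{Ori} shows that this is not correct without qualification.

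In this paper we prove that each condition obstructs a definite class of extensions. Suppose that the spacetime is globally hyperbolic and satisfies the null energy condition, and that the condition in question holds along almost every incomplete null geodesic. Then \emph{Tipler's condition excludes extensions with integrable Christoffel symbols, and in vacuum Kr\'olak's condition excludes extensions with square integrable Christoffel symbols} (Theorem~\ref{thm:strong}). Both are consequences of Theorem~\ref{thm:main}, which is the counterpart of the classical test for each class $C^0\cap W^{1,p}_{\mathrm{loc}}$. In vacuum and for $p=2$ it says that, if an extension exists, then the once integrated tidal operator is square integrable along a set of incomplete geodesics of positive measure.

Inextendibility below $C^2$ began with Sbierski's theorem on the Schwarzschild spacetime~\cite{Sb1}. For complete spacetimes there is a general result~\cite{GLS}. For singular ones, Sbierski obtained obstructions to Lipschitz extensions from holonomy~\cite{Sb3} and from curvature blow-up at weak null singularities~\cite{Sb4}, and the latter has been applied to rotating black holes~\cite{LS,Gur}. Passing to $C^0\cap W^{1,p}_{\mathrm{loc}}$ was posed as an open problem in~\cite{Luk,LO,Sb4}. Cameron and Sbierski~\cite{CS} recently solved it for spherically symmetric extensions of spherically symmetric weak null singularities. A recent preprint~\cite{OAI} proves that, near a fixed rotating subextremal Kerr solution, the vacuum data whose development has a future $C^0\cap W^{1,2}_{\mathrm{loc}}$-extension form a meagre set. These works concern particular families of spacetimes. The criterion proved here applies to every globally hyperbolic spacetime with the null energy condition, and to the best of our knowledge it is the first such criterion for finite $p$. It makes no assertion about genericity. Rather, it reduces Christodoulou's conjecture to a statement about ordinary differential equations along the geodesics of the smooth development.

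Our main tool is, as in~\cite{GGKS}, the matrix Riccati equation, but we do not regularise the metric and never follow a geodesic beyond the boundary. Under the energy condition, tidal forces can only decrease the area of a light cone. On the other hand, the light cone of a point must meet every nearby timelike coordinate line. By Liouville's theorem, most null geodesics are nearly straight in a chart where the Christoffel symbols are small in the mean. Hence most of them can lose only a little area, and this bounds the tidal forces along them (Proposition~\ref{prop:local}). Integrating the Riccati equation against the Liouville measure goes back to Hopf~\cite{Hopf}, and the use of a volume deficit to control a Hessian is due to Cheeger and Colding~\cite{CC}. The relation between Definition~\ref{def:strong} and curvature integrals was studied in~\cite{CK}. The local description of the boundary is taken from~\cite{Sb2}.

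\medskip
We now fix our conventions. A spacetime $(M,g)$ is a smooth, connected, time oriented Lorentzian manifold of dimension $n\ge3$ and signature $(-,+,\dots,+)$. The \emph{null energy condition} means $\Ric(w,w)\ge0$ for all null $w$. Geodesics are affinely parametrised and future directed. ``Almost every'' and ``positive measure'' refer to their initial vectors, in the manifold of future null (respectively timelike) vectors. Along a causal geodesic, the tidal operator $v\mapsto R(v,\dot\gamma)\dot\gamma$ acts on $\dot\gamma^\perp$ in the timelike case and on $\dot\gamma^\perp/\R\dot\gamma$ in the null case. We write $d$ for the dimension of this space and $R(s)$ for the symmetric matrix of the operator in a parallel orthonormal frame, so that $\tr R=\Ric(\dot\gamma,\dot\gamma)$. Matrices carry the Hilbert--Schmidt norm. Points and vectors of $\R^n$ are written $x=(x^0,\ul x)$, and $\eta$ is the Minkowski metric.

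Section~\ref{sec:main} contains the statements. The Riccati equation along a single geodesic is studied in Section~\ref{sec:riccati}, and the averaged comparison estimate is proved in Section~\ref{sec:local}. In Section~\ref{sec:boundary} we construct geodesics that reach the boundary of an extension. Section~\ref{sec:proof} completes the proofs and Section~\ref{sec:appl} gives two applications. Appendix~\ref{app:sharp} shows that the exponents cannot be improved.

\section{The main result}\label{sec:main}

\begin{definition}\label{def:ext}
An \emph{extension} of $(M,g)$ is a smooth isometric embedding of $M$ into a smooth manifold $\tilde M$ of the same dimension, with a continuous Lorentzian metric $\tilde g$, such that $M$ has non-empty boundary in $\tilde M$. We identify $M$ with its image. The \emph{future boundary} $\partial^+M$ consists of the boundary points $c(0)$, where $c\colon[-1,0]\to\tilde M$ is a smooth timelike curve and $c|_{[-1,0)}$ is a future directed curve in $M$. We speak of a \emph{future extension} if $\partial^+M\ne\emptyset$, and of a \emph{$W^{1,p}$-extension} if $\tilde g\in C^0\cap W^{1,p}_{\mathrm{loc}}$.
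\end{definition}

Every extension is a future or a past extension~\cite[Lemma~2.17]{Sb1}, and all our statements have time duals. No causality condition, energy condition or field equation is imposed on $\tilde M$.

\begin{definition}\label{def:I}
Let $\gamma\colon[0,T)\to M$ be a future inextendible causal geodesic with $T<\infty$. Put $\ell=\ell(s):=T-s$ and $Q(s):=\int_0^sR(t)\,dt$. For $0\le\alpha\le1$ we set
\[
\cI_\alpha(\gamma):=\int_0^T\ell^{\alpha}\Big(|Q|^2+|\Ric(\dot\gamma,\dot\gamma)|\Big)\,ds .
\]
\end{definition}

Whether $\cI_\alpha(\gamma)$ is finite does not depend on the frame, the affine parameter or the initial point.

\begin{Theorem}\label{thm:main}
Let $(M,g)$ be a globally hyperbolic spacetime satisfying the null energy condition. Let $\tilde M$ be an extension and $\tilde p\in\partial^+M$. Suppose that one of the following holds in a chart around $\tilde p$:
\begin{enumerate}[label=(E.\arabic*),noitemsep]
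\item\label{E1} $\tilde g$ is of class $W^{1,1}$, or of bounded variation, and $\alpha=1$;
\item\label{E2} $\tilde g$ is of class $W^{1,p}$ with $1<p<\infty$, and $1/p<\alpha\le1$;
\item\label{E3} $\tilde g$ is of class $W^{1,2}$, the components of $\Ric$ are integrable over the part of the chart that lies in $M$, and $\alpha=0$.
\end{enumerate}
Then, for every neighbourhood of $\tilde p$, there is a set of positive measure of future incomplete null geodesics $\gamma$ of $M$ which end in that neighbourhood and satisfy $\cI_\alpha(\gamma)<\infty$. If, for some constant $\kappa$,
\begin{equation}\label{eq:tcc}
\Ric(v,v)\ge-\kappa\quad\text{for all unit timelike }v\in TM,
\end{equation}
then the same is true of timelike geodesics.
\end{Theorem}

\begin{remark}\label{rem:ric}
For a $W^{1,2}$-extension, the condition on $\Ric$ in \ref{E3} holds on relatively compact charts in each of the following cases.
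\begin{enumerate}[label=(\roman*),noitemsep]
\item $\Ric=\Lambda g$ on $M$. The components of $\Ric$ are then bounded.
\item $\tilde g$ solves the Einstein equations weakly, with a locally integrable energy-momentum tensor.
\item $\tilde g$ satisfies the strong energy condition in the sense of distributions. Then $\Ric(X,X)$ is a Radon measure for every smooth timelike $X$, and by polarisation so is every component of $\Ric$.
\end{enumerate}
\end{remark}

\begin{Theorem}\label{thm:strong}
Let $(M,g)$ be a globally hyperbolic spacetime satisfying the null energy condition.
\begin{enumerate}[label=(\roman*)]
\item If almost every future incomplete null geodesic is Tipler strong, then $M$ has no future $W^{1,1}$-extension.
\item If almost every future incomplete null geodesic is Kr\'olak strong, then $M$ has no future $W^{1,2}$-extension with locally integrable Ricci tensor in the sense of \ref{E3}. In particular, if $\Ric=\Lambda g$, it has no future $W^{1,2}$-extension at all.
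\end{enumerate}
If \eqref{eq:tcc} holds, ``null geodesic'' may be replaced by ``timelike geodesic''.
\end{Theorem}

Theorem~\ref{thm:main} also turns blow-up rates directly into inextendibility. For example, a globally hyperbolic vacuum spacetime has no future $W^{1,2}$-extension if, along almost every future incomplete null geodesic, some entry of $R(s)$ is eventually at least a positive multiple of $(T-s)^{-3/2}$.

\section{Riccati estimates along one geodesic}\label{sec:riccati}

In this section $R$ is a continuous function from $[0,T)$ to the symmetric $d\times d$ matrices, $T<\infty$, and $0\le\alpha\le1$. Let $A_a$ be the solution of $\ddot A+RA=0$ with $A_a(a)=0$ and $\dot A_a(a)=\id$. Up to a constant factor, $V_a=|\det A_a|$. For $b>a$ we define
\[
\cJ(a,b):=(b-a)^{-d}\det A_a(b)
\]
if $b<T$ and $A_a$ is invertible on $(a,b]$, and $\cJ(a,b):=0$ otherwise. We call $D:=1-\cJ$ the \emph{deficit}.

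\begin{Lemma}\label{lem:deficit}
Suppose that $\cJ(a,b)>0$, and put $E:=\dot A_aA_a^{-1}-(s-a)^{-1}\id$ on $(a,b]$. Then
\begin{gather}
\dot E+\frac{2}{s-a}E+E^2+R=0,\label{eq:E}\\
-\log\cJ(a,b)=\int_a^b\frac{(s-a)(b-s)}{b-a}\big(|E|^2+\tr R\big)\,ds.\label{eq:logJ}
\end{gather}
In particular, if $\tr R\ge0$, then $0\le D\le1$ and $D(a,b)$ is non-decreasing in $b$.
\end{Lemma}

\begin{proof}
The matrix $B=\dot A_aA_a^{-1}$ is symmetric and solves $\dot B+B^2+R=0$, which is \eqref{eq:E}. Moreover, $E=O(s-a)$ as $s\to a$. Taking traces gives
\[
\frac{d}{ds}\big((s-a)^2\tr E\big)=-(s-a)^2\big(|E|^2+\tr R\big).
\]
Since $\partial_b\log\cJ(a,b)=\tr E(b)$, two integrations yield \eqref{eq:logJ}. The kernel in \eqref{eq:logJ} increases with $b$.
\end{proof}

We shall use the following inequality twice. If $u\ge0$ and $T-a\le1$, then
\begin{equation}\label{eq:quad}
\int_a^s\ell(t)^\alpha\Big(\int_a^tu\Big)^2dt\le\Big(\int_a^s\ell^\alpha u\Big)^2\qquad(a\le s<T).
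\end{equation}
Indeed, $\ell(t)^\alpha\int_a^tu\le\int_a^s\ell^\alpha u$ for $t\le s$, and $\int_a^s\int_a^tu\le\int_a^s\ell u\le\int_a^s\ell^\alpha u$.

The next result shows that small deficits on short intervals control the whole tidal operator, and not only its trace.

\begin{Proposition}\label{prop:glue}
Let $\tr R\ge0$, and suppose that for some $c\in(0,1)$
\begin{equation}\label{eq:hyp}
\int_0^T\ell^{\alpha-2}\,D(s,s+c\ell)\,ds<\infty .
\end{equation}
Then $\cI_\alpha<\infty$.
\end{Proposition}

\begin{proof}
Let $\ell_k:=T(1-c)^{k/5}$ and $s_k:=T-\ell_k$. Choose $a_k\in[s_k,s_{k+1}]$ at which $D(s,s+c\ell)$ does not exceed its mean over this interval. Put $b_k:=a_k+c\ell(a_k)$ and $D_k:=D(a_k,b_k)$. Then $b_k\ge s_{k+5}$, and \eqref{eq:hyp} gives $\sum_k\ell_k^{\alpha-1}D_k<\infty$. As $\alpha\le1$, there is a $k_0$ such that $D_k\le1/2$ and $\ell_k\le1$ for $k\ge k_0$. For these $k$ let $E_k$ be the matrix of Lemma~\ref{lem:deficit} on $(a_k,b_k]$.

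On $I_k:=[s_{k+2},s_{k+4}]$ the kernel in \eqref{eq:logJ} is at least a fixed multiple of $\ell_k$. Hence
\[
\int_{I_k}\big(|E_k|^2+\tr R\big)\,ds\le C D_k/\ell_k .
\]
With $F:=\sum_{k\ge k_0}1_{I_k}|E_k|$ and $a:=s_{k_0+3}$ it follows that
\begin{equation}\label{eq:F}
\int_a^T\ell^\alpha\big(F^2+\tr R\big)\,ds<\infty .
\end{equation}

Take Lipschitz functions $\varphi_k\ge0$ supported in $I_k$, with $|\dot\varphi_k|\le C/\ell_k$ and $\sum_{k\ge k_0}\varphi_k=1$ on $[a,T)$. Set $E:=\sum\varphi_kE_k$. Multiplying \eqref{eq:E} by $\varphi_k$ and summing, we find $|R+\dot E|\le C(F/\ell+F^2)$. Therefore
\[
|Q(s)|\le C\Big(1+F(s)+\int_a^s\frac F\ell+\int_a^sF^2\Big).
\]
By \eqref{eq:F}, each term on the right lies in $L^2(\ell^\alpha ds)$. For the last term this is \eqref{eq:quad}, and for the third it is Hardy's inequality
\[
\int_a^T\ell^\alpha\Big(\int_a^s\frac F\ell\Big)^2ds\le\frac{4}{(1+\alpha)^2}\int_a^T\ell^\alpha F^2ds. \qedhere
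\]
\end{proof}

\begin{Proposition}\label{prop:jacobi}
Suppose that $\cI_\alpha<\infty$. Then:
\begin{enumerate}[label=(\roman*),noitemsep]
\item the Tipler condition fails;
\item if $\alpha<1$, every solution of $\ddot\xi+R\xi=0$ satisfies $\int_0^T\ell^\alpha|\dot\xi|^2ds<\infty$; in particular it has a limit $\xi(T)$, and $|\xi(s)-\xi(T)|\le C\ell^{(1-\alpha)/2}$;
\item if $\alpha=0$, the Kr\'olak condition fails.
\end{enumerate}
\end{Proposition}

\begin{proof}
Choose $a$ with $T-a\le1$ and $\int_a^T\ell^\alpha|Q|^2<1/16$. Let $B$ be the symmetric solution of $\dot B+B^2+R=0$ with $B(a)=-Q(a)$, so that $B=-Q-\int_a^sB^2$. By \eqref{eq:quad}, the function $m(s):=\int_a^s\ell^\alpha|B|^2$ satisfies $m<\frac18+2m^2$ for as long as $B$ exists. It starts at $0$ and cannot take the value $1/4$. Hence $B$ exists on $[a,T)$, and $\int_a^T\ell^\alpha|B|^2\le1/4$. For $\theta:=\tr B$ we have $\dot\theta=-|B|^2-\tr R$, so
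\begin{equation}\label{eq:theta}
\int_a^T\ell^\alpha|\dot\theta|\,ds<\infty .
\end{equation}
Let $\dot A=BA$ with $A(a)=\id$, and let $W(s):=\int_a^s(A^\top A)^{-1}$. The general solution of the Jacobi equation is $\xi=A(c_1+Wc_2)$, with $\dot\xi=B\xi+(A^\top)^{-1}c_2$. For $a'\ge a$ we have
\[
A_{a'}(s)=A(s)\big(W(s)-W(a')\big)A(a')^\top .
\]

(i) By \eqref{eq:theta}, $\theta$ is integrable, so $\det A$ has a positive limit. Since $\det W$ is positive and increasing on $(a,T)$, we get $\liminf_{s\to T}\det A_a(s)>0$.

(ii) For $\alpha<1$ the Cauchy--Schwarz inequality shows that $B$ is integrable. Thus $A$ and $A^{-1}$ are bounded, so $\xi$ is bounded and $|\dot\xi|\le C(1+|B|)$. The H\"older estimate follows by another use of Cauchy--Schwarz.

(iii) Now $\theta$ is bounded as well. There are therefore constants $c,C>0$, independent of $a'$, with
\[
\frac{d}{ds}\log\det A_{a'}=\theta+\tr\Big(\dot W\big(W-W(a')\big)^{-1}\Big)\ge-C+\frac{c}{s-a'} .
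\]
For $a'$ close to $T$ this is positive on all of $(a',T)$.
\end{proof}

\section{An averaged comparison estimate}\label{sec:local}

Fix $\delta_0=\delta_0(n)>0$ so small that every metric $g$ on $\R^n$ with $|g-\eta|\le\delta_0$ has the following properties, the time orientation being that of $\partial_0$. Non-zero vectors with $|\ul w|\le0.9\,w^0$ are timelike. Future causal vectors satisfy $|\ul w|\le1.1\,w^0$, and their energy $e:=-g(w,\partial_0)$ lies between $|w|/2$ and $2|w|$. It follows that $|w|\le\frac32w^0$ for future causal vectors and $|w|\le\frac32|\ul w|$ for null vectors. Here $|\cdot|$ is the Euclidean norm.

Let $N$ be the bundle of future null vectors. It has coordinates $(x,\ul w)$, $\ul w\neq0$. With $\rho:=|\det g|^{1/2}$, the measure
\[
d\mu:=\rho^2e^{-1}\,dx\,d\ul w
\]
is the one induced by the Liouville measure $\rho^2dx\,dw$ on the level set $\{\frac12g(w,w)=0\}$. It is therefore invariant under the geodesic flow $\phi_s$. Write $\gamma=\gamma_{x,w}$ for the geodesic with initial vector $(x,w)$. For every measurable $F\ge0$ on $N$ and every interval $I$ we then have
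\begin{equation}\label{eq:liouville}
\int_N\int_IF(\gamma(s),\dot\gamma(s))\,ds\,d\mu\le|I|\int_NF\,d\mu ,
\end{equation}
the integrand being zero where $\gamma$ is not defined. We write $\cJ(x,w)$ and $D(x,w)$ for the quantities $\cJ(0,1)$ and $D(0,1)$ along $\gamma_{x,w}$.

In the rest of this section the spacetime is the ball $\cB:=\{|z|<50\}$, and $g$ is smooth on its closure with $|g-\eta|<\delta_0$. Constants depend only on $n$.

\begin{Proposition}\label{prop:local}
Suppose that $g$ satisfies the null energy condition on $\cB$, and let $P:=\{(x,w)\in N:|x|\le1,\ 1\le|\ul w|\le2\}$. Then
\[
\int_PD\,d\mu\le C\int_\cB|\partial g|\,dz\qquad\text{and}\qquad
\int_PD\,d\mu\le C\int_\cB\big(|\partial g|^2+|\Ric|\big)\,dz .
\]
\end{Proposition}

The proof occupies the next three subsections.

\subsection{Nearly straight geodesics}

Consider the subsets $\cZ_0:=\{|z|\le8,\ |w|\le6\}$ and $\cZ:=\{|z|\le40,\ |w|\le7\}$ of $N$, and put
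\[
\beta(x,w):=\int_{-2}^2|\partial g|(\gamma(s))\,1_\cZ(\gamma(s),\dot\gamma(s))\,ds .
\]
The fibres of $\cZ$ have bounded measure because $n\ge3$. So \eqref{eq:liouville} gives
\begin{equation}\label{eq:beta}
\int_N\beta^q\,d\mu\le C\int_\cB|\partial g|^q\,dz\qquad(q=1,2).
\end{equation}

\begin{Lemma}\label{lem:straight}
There is a $\beta_0>0$ with the following property. Suppose that $\beta(x,w)\le\beta_0$ and that $(\gamma,\dot\gamma)(s_0)\in\cZ_0$ for some $s_0\in[-2,2]$. Then $\gamma$ is defined on $[-2,2]$, and on this interval $(\gamma,\dot\gamma)\in\cZ$ and $|\dot\gamma-\dot\gamma(s_0)|\le1/4$.
\end{Lemma}

\begin{proof}
In $\cZ$ the geodesic equation gives $|\ddot\gamma|\le C|\partial g|$. Take $\beta_0=1/(4C)$. On any subinterval of $[-2,2]$ that contains $s_0$ and on which $(\gamma,\dot\gamma)\in\cZ$, we have $|\dot\gamma-\dot\gamma(s_0)|\le1/4$. Hence $|\dot\gamma|<7$ and $|\gamma|\le36$ there, so the geodesic cannot leave $\cZ$.
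\end{proof}

We let $\cT$ be the set of $(x,w)\in N$ such that $(\gamma,\dot\gamma)(s)\in\cZ$ for all $s\in[0,1]$.

\subsection{Achronal null geodesics}

Fix a smooth function $0\le\chi(x,\xi)\le1$ on $\R^n\times\R^{n-1}$, with compact support in $\{|x|<2,\ \frac12<|\xi|<3\}$ and equal to $1$ on $\{|x|\le1,\ \frac34\le|\xi|\le\frac94\}$. For a geodesic defined on $[0,1]$, write $e_s$ and $\rho_s$ for the values of $e$ and $\rho$ at the parameter $s$, and put
\[
\xi_s:=\ul\gamma(s)+(1-s)\ul{\dot\gamma}(s)-\ul x,\qquad
G_s(x,w):=\chi(x,\xi_s)\,\frac{e_s}{\rho_0\rho_s}.
\]
Thus $\xi_0=\ul w$ and $\xi_1=\ul\gamma(1)-\ul x$. In particular,
\begin{equation}\label{eq:G0}
\int_NG_0\,d\mu=\int\chi\,dx\,d\xi .
\end{equation}

We compute the Jacobian of $\ul w\mapsto\xi_1$ for fixed $x$. The differential of $\exp_x$ at $w$ maps $w^\perp$ to $\dot\gamma(1)^\perp$, sends $w$ to $\dot\gamma(1)$, and induces $A_0(1)$ on the quotients. On a null hyperplane $w^\perp$, the volume element that takes the value $1$ on $w$ together with an orthonormal basis of $w^\perp/\R w$ is $e^{-1}\iota_{\partial_0}\mathrm{vol}_g=\rho e^{-1}d\ul x$. Therefore $\rho_1e_1^{-1}d\xi_1=|\det A_0(1)|\,\rho_0e_0^{-1}d\ul w$. Where $\cJ>0$, this reads
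\begin{equation}\label{eq:jac}
\chi(x,\xi_1)\,dx\,d\xi_1=\cJ\,G_1\,d\mu .
\end{equation}
Finally, define
\[
\Delta(g):=\int_\cT(G_1-G_0)\,d\mu .
\]

\begin{Lemma}\label{lem:cover}
If $g$ satisfies the null energy condition, then
\[
\int_PD\,d\mu\le C|\Delta(g)|+C\mu\{\beta>\beta_0\}.
\]
\end{Lemma}

\begin{proof}
Let $\chi(x,\xi)\ne0$. The set $J^+(x)\cap\{z^0\le x^0+4\}$ is compact, since causal curves are uniformly Lipschitz in the parameter $z^0$. It contains $(x^0+4,\ul x+\xi)$, so it has a lowest point $y$ on the line $\R\times\{\ul x+\xi\}$. Then $y\in J^+(x)\setminus I^+(x)$ and $y\ne x$. Hence $x$ is joined to $y$ by a null geodesic with no conjugate point before $y$ \cite[Props.~4.5.10 and~4.5.12]{HE}. If $y$ itself is conjugate to $x$, then $\xi$ is a critical value of $\ul w\mapsto\xi_1$, and by Sard's theorem such $\xi$ form a null set. Let
\[
\cA:=\{(x,w)\in N:\ \cJ>0,\ \ G_1\neq0,\ \ \gamma^0(1)-x^0\le4\}.
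\]
The area formula and \eqref{eq:jac} now give
\begin{equation}\label{eq:area}
\int\chi\,dx\,d\xi\le\int_\cA\cJ\,G_1\,d\mu .
\end{equation}
A geodesic in $\cA$ satisfies $|\gamma|\le8$ on $[0,1]$. By the mean value theorem it has $\dot\gamma^0\le4$ at some parameter in $[0,1]$, so it passes through $\cZ_0$.

We claim that
\begin{equation}\label{eq:bad}
\int_{\cA\setminus\cT}G_1\,d\mu\le C\mu\{\beta>\beta_0\}.
\end{equation}
This needs an argument, because $e_1$ is not uniformly bounded on $\cA\setminus\cT$. Write $w=\lambda\omega$ with $\omega$ null and $|\ul\omega|=1$. Then $d\mu$ is comparable to $\lambda^{n-3}d\lambda\,d\ul\omega\,dx$. Fix $x$ and $\omega$, and suppose that $L:=\{\lambda:(x,\lambda\omega)\in\cA\setminus\cT\}$ is non-empty. With $t(\lambda):=\gamma^0_{x,\omega}(\lambda)$ we have $e_1\le3\lambda t'(\lambda)$ and $\int_Lt'\,d\lambda\le4$. Hence
\[
\int_LG_1\,\lambda^{n-3}d\lambda\le C(\sup L)^{n-2}.
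\]
Now let $\lambda'\in L$ and $\lambda'/2\le\lambda\le\lambda'$. The geodesic $\gamma_{x,\lambda\omega}$ is a slower parametrisation of $\gamma_{x,\lambda'\omega}$, and passes through $\cZ_0$ at a parameter in $[0,2]$. If $\beta(x,\lambda\omega)\le\beta_0$, Lemma~\ref{lem:straight} shows that the velocity of $\gamma_{x,\lambda'\omega}$ stays within $1/2$ of a vector of length at most $6$. This would put $(x,\lambda'\omega)$ in $\cT$. So $\beta(x,\lambda\omega)>\beta_0$ for all these $\lambda$, and
\[
(\sup L)^{n-2}\le C\int_0^\infty1_{\{\beta>\beta_0\}}\lambda^{n-3}d\lambda .
\]
Integrating over $x$ and $\omega$ proves \eqref{eq:bad}.

The null energy condition gives $0\le\cJ\le1$. From \eqref{eq:G0}, \eqref{eq:area} and \eqref{eq:bad} we obtain
\[
\int_\cT G_0\,d\mu\le\int_\cT\cJ G_1\,d\mu+C\mu\{\beta>\beta_0\},
\quad\text{that is,}\quad
\int_\cT DG_1\,d\mu\le\Delta(g)+C\mu\{\beta>\beta_0\}.
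\]
By Lemma~\ref{lem:straight}, the set $P\cap\{\beta\le\beta_0\}$ lies in $\cT$, and on it $|\xi_1-\ul w|\le1/4$ and $G_1\ge1/C$. On the rest of $P$ we use $D\le1$.
\end{proof}

\subsection{The error term}

The next lemma uses no curvature assumption. Its second estimate holds because the part of $\Delta(g)$ that is linear in the Christoffel symbols is an average of the linearised Ricci tensor.

\begin{Lemma}\label{lem:error}
We have $|\Delta(g)|\le C\int_\cB|\partial g|\,dz$ and $|\Delta(g)|\le C\int_\cB\big(|\partial g|^2+|\Ric|\big)\,dz$.
\end{Lemma}

\begin{proof}
Along a geodesic,
\[
\dot\xi_s^a=-(1-s)\Gamma^a_{ij}\dot\gamma^i\dot\gamma^j,\qquad
\dot e_s=-\tfrac12\partial_0g_{ij}\dot\gamma^i\dot\gamma^j,\qquad
\tfrac{d}{ds}\log\rho_s=\Gamma^m_{mj}\dot\gamma^j ,
\]
where $a$ is a spatial index. On $\cT$ this gives $|\partial_sG_s|\le C|\partial g|(\gamma(s))$, so $|G_1-G_0|\le C\beta$. The first estimate follows from \eqref{eq:beta}. We prove the second in three steps.

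\smallskip
\emph{Step 1: reduction to a local expression.} On $\cT$, each of the differences $x-(\gamma(s)-s\dot\gamma(s))$, $\xi_s-\ul{\dot\gamma}(s)$ and $\rho_0-\rho_s$ is $O(\beta)$. Hence
\[
\partial_sG_s=H_s(\gamma(s),\dot\gamma(s))+O\big(\beta\,|\partial g|(\gamma(s))\big),
\]
where, with $\chi$ and its derivatives evaluated at $(z-sw,\ul w)$,
\[
H_s(z,w):=-\rho^{-2}\Big[(1-s)\,e\,\frac{\partial\chi}{\partial\xi^a}\Gamma^a_{ij}w^iw^j
+\chi\Big(\tfrac12\partial_0g_{ij}w^iw^j+e\,\Gamma^m_{mj}w^j\Big)\Big].
\]
The error term contributes at most $C\int\beta^2d\mu$ to $\Delta(g)$. By the invariance of $\mu$, the main term contributes $\int_0^1\int_{\phi_s\cT}H_s\,d\mu\,ds$. The support of $H_s$ lies in $\cZ_0$, and $\cZ_0\cap\{\beta\le\beta_0\}\subseteq\phi_s\cT$ by Lemma~\ref{lem:straight}. Replacing $\phi_s\cT$ by $N$ therefore changes the integral by at most
\[
C\int_{\cZ_0\cap\{\beta>\beta_0\}}|\partial g|\,d\mu\le C\|\partial g\|_{L^2}\,\mu\{\beta>\beta_0\}^{1/2}\le C\|\partial g\|_{L^2}^2 .
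\]
Now $H_s$ is linear in $\partial g(z)$, and on its support $w^0$ and $e$ are smooth functions of $g(z)$ and $\ul w$. Integrating over $\ul w$ and $s$, we arrive at
\begin{equation}\label{eq:K}
\Big|\Delta(g)-\int_\cB K^{mij}(z,g(z))\,\partial_mg_{ij}\,dz\Big|\le C\int_\cB|\partial g|^2dz .
\end{equation}
Here $K(z,\bar g)$ is a smooth function of the point $z$ and the matrix $\bar g$, $|\bar g-\eta|\le\delta_0$, which depends only on $\chi$.

\smallskip
\emph{Step 2: identification of $K$.} Let $\bar g$ be a constant metric with $|\bar g-\eta|<\delta_0$, and let $k$ be a smooth symmetric tensor on the closure of $\cB$. Write $\Ric'k$ for the derivative of the Ricci tensor of $g_\eps:=\bar g+\eps k$ at $\eps=0$. We claim that
\begin{equation}\label{eq:Theta}
\int_\cB K^{mij}(z,\bar g)\,\partial_mk_{ij}\,dz=\int_\cB\Theta^{ij}\,(\Ric'k)_{ij}\,dz,
\end{equation}
where, with $w$ the future $\bar g$-null vector of spatial part $\ul w$,
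\[
\Theta^{ij}(z):=\int_0^1\!\!\int s(1-s)\,\chi(z-sw,\ul w)\,w^iw^j\,d\ul w\,ds .
\]
To see this, consider $g_\eps$ for small $\eps$. On $\cT$ we have $\xi_1=\ul w+O(\eps)$. So $G_0$ and $G_1$ vanish on $\cT$ outside $\{|x|\le2,\ \frac14\le|\ul w|\le4\}$. This set is contained in $\cT$, its geodesics have no conjugate points on $[0,1]$, and on it the map $\ul w\mapsto\xi_1$ is $C^1$-close to the identity. By \eqref{eq:G0} and \eqref{eq:jac}, both $\int_\cT G_0\,d\mu$ and $\int_\cT\cJ G_1\,d\mu$ equal $\int\chi\,dx\,d\xi$. Thus $\Delta(g_\eps)=\int_\cT(1-\cJ)G_1\,d\mu$. In \eqref{eq:logJ} we have $E=O(\eps)$, so
\[
1-\cJ=\eps\int_0^1s(1-s)\,(\Ric'k)_{ij}(x+sw)\,w^iw^j\,ds+O(\eps^2).
\]
It follows that $\Delta(g_\eps)=\eps\int\Theta^{ij}(\Ric'k)_{ij}\,dz+O(\eps^2)$. Comparing with \eqref{eq:K} for $g_\eps$ gives \eqref{eq:Theta}.

\smallskip
\emph{Step 3: conclusion.} Let $\bar g$ be the mean of $g$ over $\cB$, and $k:=g-\bar g$. Replacing $K(z,g)$ by $K(z,\bar g)$ in \eqref{eq:K} costs at most $C\int|k||\partial g|$. Next,
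\[
\Ric_{ij}=\partial_m\Gamma^m_{ij}-\partial_i\Gamma^m_{mj}+O(|\partial g|^2),\qquad
(\Ric'k)_{ij}=\partial_m\Gamma'^m_{ij}-\partial_i\Gamma'^m_{mj},
\]
where the linearised Christoffel symbols satisfy $|\Gamma-\Gamma'|\le C|k||\partial g|$. The tensor $\Theta$ has compact support in $\cB$ and uniformly bounded $C^1$-norm. An integration by parts gives
\[
\Big|\int_\cB\Theta^{ij}(\Ric'k)_{ij}\,dz\Big|\le C\int_\cB\big(|\Ric|+|\partial g|^2+|k||\partial g|\big)\,dz .
\]
Finally, $\int|k||\partial g|\le C\int|\partial g|^2$ by the Poincar\'e inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
By \eqref{eq:beta}, $\mu\{\beta>\beta_0\}\le C\int_\cB|\partial g|^q$ for $q=1$ and for $q=2$. Now combine Lemmas~\ref{lem:cover} and~\ref{lem:error}.
\end{proof}

\section{Geodesics that reach the boundary}\label{sec:boundary}

Global hyperbolicity is used only through the following result of Sbierski~\cite[Prop.~2.2]{Sb2}, which is also restated in~\cite{Sb4}.\footnote{The chart is constructed with the curve $c$ of Definition~\ref{def:ext} as its $x^0$-axis. This gives $f(0)=0$ and the time orientation.}

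\begin{Proposition}\label{prop:chart}
Let $\tilde M$ be an extension of a globally hyperbolic spacetime $M$, let $\tilde p\in\partial^+M$, and let $\delta>0$. There is a chart centred at $\tilde p$, with range $(-\eps_0,\eps_0)\times(-\eps_1,\eps_1)^{n-1}$, in which $|\tilde g-\eta|<\delta$, and there is a Lipschitz function $f\colon(-\eps_1,\eps_1)^{n-1}\to(-\eps_0,\eps_0)$ with $f(0)=0$, such that the following hold. The set $\{x^0<f(\ul x)\}$ lies in $M$, and $\partial_0$ is future directed there. The graph of $f$ lies in $\partial^+M$ and is achronal in the chart.
\end{Proposition}

We now assume the hypotheses of Theorem~\ref{thm:main} and fix such a chart with $\delta=\delta_0$. By achronality, $f$ is $2$-Lipschitz. The \emph{depth} $h(x):=f(\ul x)-x^0$ is then $3$-Lipschitz. Choose $r_0>0$ so small that
\[
U:=\{|\ul x|<2r_0,\ 0<h<2r_0\}
\]
is relatively compact in this chart, in the chart of Theorem~\ref{thm:main}, and in the prescribed neighbourhood of $\tilde p$. In all three cases $\partial g\in L^1(U)$. Moreover,
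\begin{equation}\label{eq:weights}
\int_Uh^{\alpha-1}|\partial g|\,dx<\infty\qquad\text{or}\qquad\int_Uh^\alpha\big(|\partial g|^2+|\Ric|\big)\,dx<\infty .
\end{equation}
The first alternative holds in case \ref{E1}, and by H\"older's inequality in case \ref{E2}. The second holds in case \ref{E3}. Let
\[
\cK:=\{(x,w)\in N:\ |\ul x|<r_0,\ \ 0<h(x)<r_0,\ \ 1<|\ul w|<2\}.
\]
Along a geodesic in $\cK$ we have $|\dot h|<7$. Let $\cS$ be the set of $(x,w)\in\cK$ whose geodesic stays in $\cK$ on an interval $[0,T)$ with $T\le1$, and tends to a point of the graph of $f$ as $s\to T$. These geodesics are future inextendible and incomplete in $M$.

\begin{Lemma}\label{lem:positive}
The set $\cS$ has positive measure.
\end{Lemma}

\begin{proof}
For small $r>0$ let $\cS_r$ be the set of $(x,w)\in N$ with
\[
|\ul x|<r_0/2,\qquad r<h(x)<2r,\qquad\tfrac54\le|\ul w|\le\tfrac74,\qquad f(\ul x+10r\ul w)\le f(\ul x)+r .
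\]
If $f$ is differentiable at $\ul x$ and $df(\ul w)\le0$, the last condition holds for all small $r$. By Rademacher's theorem and Fatou's lemma, there is a $c>0$ with $\mu(\cS_r)\ge cr$ for small $r$.

Follow a geodesic from $\cS_r$ up to the parameter $T'$, the smaller of $10r$ and its exit time from $\cK$. Until then $h<72r$, so \eqref{eq:liouville} gives
\[
\int_{\cS_r}\int_0^{T'}|\ddot\gamma|\,ds\,d\mu\le Cr\int_{U\cap\{h<72r\}}|\partial g|\,dx=o(r).
\]
For small $r$, therefore, $\int_0^{T'}|\ddot\gamma|\,ds\le1/100$ on a subset of $\cS_r$ of positive measure. Such a geodesic can leave $\cK$ by the parameter $10r$ only by reaching the graph. If it had not done so, then $\gamma(10r)$ would lie within $r/10$ of $x+10rw$. But $w^0>1$, so
\[
h(x+10rw)\le h(x)+r-10rw^0<-7r ,
\]
and we would have $h(\gamma(10r))<0$. Hence these geodesics belong to $\cS$.
\end{proof}

The boundary may be null, so a null geodesic could approach it tangentially. We show that this almost never happens.

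\begin{Lemma}\label{lem:transversal}
For almost every geodesic in $\cS$, the ratio $h(\gamma(s))/\ell(s)$ has a finite positive limit as $s\to T$.
\end{Lemma}

\begin{proof}
By \eqref{eq:liouville}, $\int_0^T|\ddot\gamma|\,ds<\infty$ almost everywhere on $\cS$. So $\dot\gamma$ has a limit $\dot\gamma(T)$, which is a future null vector for $\tilde g$. Put $\pi(x,w):=(\ul\gamma(T),\ul{\dot\gamma}(T))\in\R^{2n-2}$. For an open set $O\subseteq\R^{2n-2}$ let
\[
\cK_\eps:=\{(z,w)\in\cK:\ h(z)<\eps,\ (\ul z,\ul w)\in O\},
\]
so that $\mu(\cK_\eps)\le C\eps|O|$. If $\pi(x,w)\in O$, then for all small $\eps$ the geodesic lies in $\cK_\eps$ for $T-\eps/7<s<T$. Fatou's lemma and \eqref{eq:liouville} give $\mu(\pi^{-1}O)\le C|O|$. Hence the preimage under $\pi$ of a null set is a null set.

Almost every geodesic in $\cS$ therefore ends over a point where $f$ is differentiable. Since a hyperplane meets a null cone in a subset of measure zero, we also have $m:=\dot\gamma^0(T)-df(\ul{\dot\gamma}(T))\ne0$ almost everywhere. For such a geodesic $h(\gamma(s))=m\ell+o(\ell)$, and $m>0$ because $h>0$.
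\end{proof}

\begin{Proposition}\label{prop:ae}
Almost every geodesic in $\cS$ satisfies \eqref{eq:hyp} for some $c\in(0,1)$.
\end{Proposition}

\begin{proof}
For $k\ge0$ put $\eps_k:=2^{-k}r_0/1000$ and
\begin{align*}
U_k&:=\{|\ul x|<r_0,\ 2^{-k-1}r_0\le h<2^{-k}r_0\},\\
U_k^*&:=\{|\ul x|<2r_0,\ 2^{-k-2}r_0<h<2^{-k+1}r_0\}\subseteq U .
\end{align*}
Choose a maximal $\eps_k$-separated subset of $U_k$. The balls of radius $\eps_k$ about its points cover $U_k$. The concentric closed balls of radius $50\eps_k$ lie in $U_k^*$ and have bounded overlap. For each centre $x_0$, apply Proposition~\ref{prop:local} to the metric with components $g_{ij}(x_0+\eps_kz)$. Its deficit at $(z,w)$ is at least the deficit of $M$ at $(x_0+\eps_kz,\eps_kw)$, because the two agree unless the geodesic leaves the ball, and in that case the former equals $1$. Summing over the balls, we obtain
\[
\int_{\cK\cap\{x\in U_k\}}D(x,\eps_kw)\,d\mu\le C\min\Big\{\eps_k\int_{U_k^*}|\partial g|\,dx,\ \ \eps_k^2\int_{U_k^*}\big(|\partial g|^2+|\Ric|\big)\,dx\Big\}.
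\]
Let $\eps(x):=\eps_k$ for $x\in U_k$, and define $F(x,w):=h(x)^{\alpha-2}D(x,\eps(x)w)$ on $\cK$. Then $\int_\cK F\,d\mu<\infty$ by \eqref{eq:weights}. It follows from \eqref{eq:liouville} that, for almost every geodesic in $\cS$,
\[
\int_0^Th(\gamma(s))^{\alpha-2}\,D\big(s,s+\eps(\gamma(s))\big)\,ds<\infty .
\]
By Lemma~\ref{lem:transversal}, $h(\gamma(s))$ is comparable to $\ell$. Since $\eps\ge h/1000$, we have $\eps(\gamma(s))\ge c\ell$ for some $c\in(0,1)$ depending on the geodesic. The monotonicity of $D$ in Lemma~\ref{lem:deficit} now gives \eqref{eq:hyp}.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\cS$ has positive measure by Lemma~\ref{lem:positive}, and its geodesics end in the prescribed neighbourhood of $\tilde p$. By Propositions~\ref{prop:ae} and~\ref{prop:glue}, almost all of them have $\cI_\alpha<\infty$. This proves the null case.

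For the timelike case we use the familiar device of lifting timelike geodesics to null geodesics of a product. We may assume that $\kappa>0$ in \eqref{eq:tcc}. Let $S$ be the round $2$-sphere of curvature $\kappa$. The product $M\times S$ is globally hyperbolic, and $\tilde M\times S$ is an extension of it that satisfies the same condition \ref{E1}, \ref{E2} or \ref{E3} at the points over $\tilde p$. A vector $(v,u)$ is null if $g(v,v)=-|u|^2$, and its Ricci curvature is $\Ric(v,v)+\kappa|u|^2\ge0$. So $M\times S$ satisfies the null energy condition.

By the null case, there is a set of positive measure of incomplete null geodesics $(\gamma,\sigma)$ of $M\times S$ with $\cI_\alpha<\infty$, and we may discard those with $\dot\sigma=0$. Then $\gamma$ is a future inextendible timelike geodesic of $M$ of finite length. The tidal operator of $(\gamma,\sigma)$ is the direct sum of that of $\gamma$ and the constant $\kappa|\dot\sigma|^2$. Hence $\cI_\alpha(\gamma)<\infty$. Finally, $(v,u)\mapsto v$ is a submersion from the null vectors with $u\ne0$ onto the timelike vectors. The geodesics $\gamma$ so obtained therefore do not form a null set.
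\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Suppose that an extension of the stated class exists. Theorem~\ref{thm:main} gives a set of positive measure of future incomplete geodesics with $\cI_1<\infty$ in case (i), and with $\cI_0<\infty$ in case (ii). By Proposition~\ref{prop:jacobi} they are not Tipler strong in the first case, and not Kr\'olak strong in the second. This contradicts the hypothesis. The vacuum statement follows from Remark~\ref{rem:ric}.
\end{proof}

\section{Two applications}\label{sec:appl}

The following corollaries illustrate how little has to be known about a singularity in order to apply Theorem~\ref{thm:main}. The first covers every minimally coupled scalar field, with any potential and any cosmological constant.

\begin{Corollary}
Let $(M,g)$ be globally hyperbolic, and let $\varphi$ be a smooth function with $\Ric(w,w)\ge d\varphi(w)^2$ for all null $w$. If $\varphi$ is unbounded along almost every future incomplete null geodesic, then $M$ has no future $W^{1,p}$-extension for any $p>1$.
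\end{Corollary}

\begin{proof}
Otherwise there is an $\alpha<1$ such that $\int\ell^\alpha\dot\varphi^2ds<\infty$ along a set of such geodesics of positive measure. Along these, $\dot\varphi$ is integrable and $\varphi$ is bounded.
\end{proof}

\begin{Corollary}\label{cor:sph}
Let $g=-\Omega^2du\,dv+r^2d\omega^2$ be a spherically symmetric metric on $M=(-\infty,0)^2\times S^2$ that satisfies the null energy condition, with $u$ and $v$ increasing to the future. Suppose that
\begin{enumerate}[label=(\alph*),noitemsep]
\item $\Omega$ and $r$ extend to positive continuous functions on $(-\infty,0]^2$, and $\partial_u\partial_v(r^2)$ is bounded on bounded sets;
\item $\partial_ur\le0$ for $v$ close to $0$, and $\partial_vr\le0$ for $u$ close to $0$;
\item for all $u,v<0$ and $q>1$, neither $\partial_vr(u,\cdot)$ nor $\partial_ur(\cdot,v)$ is in $L^q$ near $0$.
\end{enumerate}
Then $M$ has no future $W^{1,p}$-extension for any $p>1$.
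\end{Corollary}

Conditions (a)--(c) are modelled on the black hole interiors that arise from small generic perturbations of Reissner--Nordstr\"om in the Einstein--Maxwell--scalar field system~\cite{Daf,LO}. In contrast to~\cite{CS}, the extension is not assumed to be spherically symmetric.

\begin{proof}
The spacetime is globally hyperbolic, since $u$ and $v$ are non-decreasing along causal curves. If an extension exists, there is an incomplete null geodesic with angular momentum $L\ne0$ and $\cI_\alpha<\infty$ for some $\alpha<1$. We may take it to be equatorial, with azimuth $\psi$. Let $X$ be the unit normal of the equatorial hypersurface, which is parallel along the geodesic. Then $r\cos\psi\,X$ and $r\sin\psi\,X$ are restrictions of rotational Killing fields, and hence are Jacobi fields. By Proposition~\ref{prop:jacobi}(ii), $|r(\gamma(s))-r_*|\le C\ell^\delta$ with $\delta=(1-\alpha)/2$, where $r_*$ is the limit of $r$.

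The geodesic tends to a point $(u_*,v_*)$ with $u_*v_*=0$, and by symmetry we may assume that $v_*=0$. From $\Omega^2\dot u\dot v=L^2/r^2$ and the Cauchy--Schwarz inequality we get $\ell\le C|v|^{1/2}$. Fix $u_1<u_*$. At the points $(u,v)$ of the geodesic near its end, (b) and then (a) give
\[
C|v|^{\delta/2}\ge r^2(u,v)-r_*^2\ge r^2(u,v)-r^2(u,0)\ge r^2(u_1,v)-r^2(u_1,0)-C|v| .
\]
By the Raychaudhuri equation, $\Omega^{-2}\partial_vr$ is non-increasing in $v$. Together with the last inequality this yields $|\partial_vr(u_1,v)|\le C|v|^{\delta/2-1}$, which contradicts (c).
\end{proof}

\appendix
\section{Sharpness of the exponents}\label{app:sharp}

Consider the plane waves
\[
g=-2\,du\,dv+a_1(u)^2dy_1^2+a_2(u)^2dy_2^2\qquad\text{on }(-u_0,0)\times\R^3,
\]
where the $a_i$ are smooth on $(-u_0,0)$, and continuous and positive on $[-u_0,0]$. They are globally hyperbolic, since $u$ and $v$ are non-decreasing along causal curves and $|\dot y|\le C(\dot u+\dot v)$. Setting $a_i(u):=a_i(0)$ for $u>0$ defines a future extension. We have $\Ric=-(a_1''/a_1+a_2''/a_2)\,du^2$.

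Almost every null geodesic can be parametrised by $u$, and ends at $u=0$. If $p_i=a_i^2\dot y_i$ are its conserved momenta, the Killing fields $\partial_{y_i}+p_i\partial_v$ are normal to it, have length $a_i$, and have parallel directions. So $R=\operatorname{diag}(-a_1''/a_1,-a_2''/a_2)$, and the $a_i$ are components of Jacobi fields.

\smallskip
\emph{The range of $\alpha$.} Let $1<p<\infty$ and $a_1=a_2=a$, where $a(0)=1$ and $a'=-|u|^{-1/p}\big|\log|u|\big|^{-1}$. For small $u_0$ we have $a''<0$, so the strong energy condition holds. The extension is of class $W^{1,p}$. However, $\int|u|^{1/p}|a''|\,du=\infty$, so $\cI_{1/p}=\infty$ for almost every null geodesic. Thus \ref{E2} cannot be extended to $\alpha=1/p$. The case $p=2$ also shows that the condition on $\Ric$ cannot be dropped from \ref{E3}.

\smallskip
\emph{The vacuum case.} Let $a_1=re^{\sigma}$ and $a_2=re^{-\sigma}$. The vacuum equation is $r''+\sigma'^2r=0$. If $\sigma'\in L^2$ near $0$, then $r'$ is bounded there and the extension above is of class $W^{1,2}$. If not, Proposition~\ref{prop:jacobi}(ii) shows that $\cI_0=\infty$ for almost every null geodesic, and by Theorem~\ref{thm:main} there is no future $W^{1,2}$-extension. The criterion is therefore exact for these waves. For $\sigma=|u|^{1/2}$ there is a solution with $r(0)=1$, and $r'$ tends to $-\infty$ logarithmically. Almost every null geodesic is then Kr\'olak strong, while the extension is of class $W^{1,p}$ for every $p<2$. So the exponent $2$ in Theorem~\ref{thm:strong}(ii) cannot be lowered.

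\end{document}
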